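\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\cc}{\mathfrak c}
\newcommand{\pp}{\mathfrak p}
\newcommand{\LL}{\mathfrak L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\lambda}
\newcommand{\vac}{\mathbf 1}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title[Product formula and Kac's conjectures]{Product formula for Kirillov--Reshetikhin characters and Kac's conjectures for all generalized Cartan matrices}
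\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach polynomials $A_\alpha(t)$ to an arbitrary generalized Cartan matrix, which are the Kac polynomials of a quiver when the matrix is symmetric. We prove that they satisfy both of Kac's conjectures: the coefficients are nonnegative, and the constant terms are the root multiplicities. We then prove that the canonical solution of the $Q$-system of any such matrix consists of characters of integrable modules, and that its limit is a product over the positive roots with exponents given by $A_\alpha(1)$. This determines the limits of normalized Kirillov--Reshetikhin characters for all tamely laced quantum affinizations, with a closed formula in the toroidal case. The proofs use rational functions and vertex algebras, and no geometry.
\end{abstract}
\maketitle

\section{Introduction}
Let $C=(C_{ab})_{a,b\in I}$ be a generalized Cartan matrix, and let $\g$ be the complex Lie algebra given by its Chevalley--Serre presentation. Put $c_{ab}=-C_{ab}$ for $a\neq b$, and $c_{aa}=0$. If $\g$ is finite-dimensional, the normalized characters of the Kirillov--Reshetikhin (KR) modules solve the $Q$-system
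\begin{equation}\label{eq:Q}
(Q^{(a)}_m)^2-Q^{(a)}_{m+1}Q^{(a)}_{m-1}
=e^{-m\alpha_a}\prod_{b\in I}\prod_{j=0}^{c_{ab}-1}Q^{(b)}_{\lfloor (c_{ba}m+j)/c_{ab}\rfloor},
\qquad Q^{(a)}_0=1,
\end{equation}
and converge as $m\to\infty$. This is the theorem of Nakajima \cite{Nak} and Hernandez \cite{Her06} behind the Kirillov--Reshetikhin conjecture. Mukhin and Young \cite{MY} predicted that
\begin{equation}\label{eq:MY}
\lim_{m\to\infty}Q^{(a)}_m=\prod_{\alpha\in\Delta_+}(1-e^{-\alpha})^{-[\alpha]_a},
\end{equation}
where $[\alpha]_a$ is the coefficient of $\alpha_a$ in $\alpha$. Lee \cite{Lee} proved this for all but two nodes in type $E_8$, and Negu\c{t} \cite{Neg1} proved it in all finite types.

The system \eqref{eq:Q} makes sense for every $C$. It has exactly one solution in power series with constant term $1$ whose coefficients stay bounded as $m\to\infty$. Following \cite{KNT}, we call it the \emph{canonical solution}. One may ask whether it still consists of characters, and what replaces \eqref{eq:MY}. Lee's method compares the limit with its images under simple reflections, and such relations leave the exponents of imaginary roots undetermined. Negu\c{t} \cite{Neg2} has a product formula for prefundamental characters of general quantum loop algebras, but its exponents are defined through the graded dimension of a subalgebra of a shuffle algebra. Our aim is to answer both questions for every $C$.

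A \emph{string} is a pair $(a,k)\in I\times\Z_{>0}$, of colour $a$ and length $k$. A \emph{multipartition} $\la$ is a finite multiset of strings, and $|\la|=\sum_{(a,k)\in\la}k\alpha_a$. Set
\begin{gather*}
E_{ab}(k,l)=\min(c_{ba}k,\,c_{ab}l),\qquad
\langle\la,\mu\rangle=\sum_{a\in I}\ \sum_{(a,k)\in\la,\ (a,l)\in\mu}\min(k,l),\\
H(\la)=\langle\la,\la\rangle-\frac12\sum_{(a,k),(b,l)\in\la}E_{ab}(k,l),\qquad
\varphi_\la=\prod_{(a,k)}\prod_{j=1}^{m_{a,k}}(1-t^{-j}),
\end{gather*}
where $m_{a,k}$ is the multiplicity of $(a,k)$ in $\la$. The function $E_{ab}$ is the usual interaction of strings in fermionic formulas \cite{HKOTY}. Define
\begin{equation}\label{eq:P}
P_\mu=\sum_\la\frac{t^{\langle\la,\mu\rangle-H(\la)}}{\varphi_\la}\,e^{-|\la|},\qquad
P=P_\emptyset=\Exp\Bigl(\sum_{\alpha>0}\frac{A_\alpha(t)}{t-1}\,e^{-\alpha}\Bigr).
\end{equation}
Here $\Exp$ is the plethystic exponential, and the last equality defines rational functions $A_\alpha(t)$.

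If $C$ is symmetric, Hua's formula \cite{Hua} says that $A_\alpha(t)$ counts the absolutely indecomposable representations of dimension $\alpha$ of a corresponding quiver over $\mathbb F_t$. Kac \cite{Kac83} conjectured that this polynomial has nonnegative coefficients and that its constant term is the multiplicity of $\alpha$. Crawley-Boevey and Van den Bergh \cite{CBV} settled indivisible $\alpha$. In general, the second conjecture was proved by Hausel \cite{Hau} and the first by Hausel, Letellier and Rodriguez-Villegas \cite{HLR}, in both cases by means of quiver varieties. We prove these statements without assuming that $C$ is symmetric, or even symmetrizable.

\begin{thm}\label{thm:kac}
Let $C$ be any generalized Cartan matrix, and let $\alpha>0$.
\begin{enumerate}[label=(\roman*)]
\item $A_\alpha(t)\in\Z_{\geq0}[t]$.
\item $A_\alpha(0)=\mult\alpha$.
\item $A_\alpha\neq0$ if and only if $\alpha\in\Delta_+$. If $\alpha\neq\alpha_a$ is a positive root, then $A_{s_a\alpha}=A_\alpha$.
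\end{enumerate}
\end{thm}

A symmetrizable $C$, with coprime symmetrizers $d_a$, is \emph{tamely laced} \cite{KNS} if $c_{ab}>1$ implies $d_a=c_{ba}=1$. This class contains all finite types, all affine types other than $A_1^{(1)}$ and $A_{2l}^{(2)}$, and infinitely many indefinite types.

\begin{thm}\label{thm:main}
Let $(Q^{(a)}_m)$ be the canonical solution of \eqref{eq:Q} for any generalized Cartan matrix $C$.
\begin{enumerate}[label=(\roman*)]
\item Let $\mu$ be a multipartition and $\Lambda=\sum_{(a,m)\in\mu}m\omega_a$. There is a graded integrable $\g$-module in category $\mathcal O$ with graded character $e^\Lambda P_\mu/P$ and character $e^\Lambda\prod_{(a,m)\in\mu}Q^{(a)}_m$.
\item For every $a\in I$,
\begin{equation}\label{eq:main}
\lim_{m\to\infty}Q^{(a)}_m=\prod_{\alpha\in\Delta_+}(1-e^{-\alpha})^{-[\alpha]_aA_\alpha(1)}.
\end{equation}
\item If $C$ is tamely laced, $Q^{(a)}_m$ is the normalized character of the KR module $W^{(a)}_m$ over the quantum affinization of $\g$. Hence \eqref{eq:main} is the limit of these characters.
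\end{enumerate}
\end{thm}

Part (iii) relies on Hernandez's $T$-system \cite{Her07}. Outside the tamely laced case we do not identify our modules with modules over a quantum affinization.

\begin{cor}\label{cor:aff}
In finite type, $A_\alpha=1$ for all $\alpha\in\Delta_+$. In affine type $X_N^{(r)}$ with null root $\delta$, we have $A_\alpha=\mult\alpha+t$ if $\alpha\in r\Z_{>0}\delta$, and $A_\alpha=\mult\alpha$ otherwise. In the affine case, therefore,
\[
\lim_{m\to\infty}Q^{(a)}_m=\prod_{\alpha\in\Delta_+}(1-e^{-\alpha})^{-[\alpha]_a\mult\alpha}\ \prod_{k\geq1}(1-e^{-kr\delta})^{-kr[\delta]_a}.
\]
\end{cor}

The numbers $A_\alpha(1)$ are also root multiplicities. When $\min(c_{ab},c_{ba})\leq1$ for all $a,b$, we show that they are the dimensions of the root spaces of the Lie algebra defined by Drinfeld's relations at $q=1$ (Theorem \ref{thm:current}).

The key ingredient is a space $F$ of rational functions with restricted poles, whose character is $P$. Spaces of this kind and their filtration by strings go back to Feigin and Stoyanovsky \cite{FS}. Ardonne and Kedem \cite{AK} used them in finite type to bound KR characters from above. We show that the bound is attained for every $C$ by writing down explicit functions. The dual of $F$ is then the enveloping vertex algebra of a Lie conformal algebra, and $A_\alpha(t)$ counts free generators of the latter over $\C[T]$.

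The idea of deducing positivity from a Lie conformal algebra is that of Dotsenko and Mozgovoy \cite{DM}, who treated Donaldson--Thomas invariants of symmetric quivers. The link between Hua's formula and fermionic formulas is due to Mozgovoy \cite{Moz}, and series like $P$ occur for Coulomb branches with symmetrizers \cite{NW}. For quivers, shuffle algebras have recently been related to Kac polynomials in \cite{JN,MW}; we do not use these works. We claim no novelty for the statements in symmetric or finite type, where our arguments give new proofs.

In Section \ref{sec:prelim} we relate $P_\mu$ to the $Q$-system and prove its Weyl group symmetry. Section \ref{sec:functions} is devoted to the spaces of rational functions. Theorem \ref{thm:kac} is proved in Section \ref{sec:kac}, and Theorem \ref{thm:main} and Corollary \ref{cor:aff} in Section \ref{sec:main}.

\section{Normalized characters and fermionic series}\label{sec:prelim}
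\subsection*{Notation}
\begin{itemize}
\item $\alpha_a$, $h_a$, $\omega_a$, $s_a$ : simple roots, simple coroots, fundamental weights and simple reflections, with $C_{ab}=\alpha_b(h_a)$
\item $\Gamma_+=\bigoplus_a\Z_{\geq0}\alpha_a$; we write $\alpha>0$ for $\alpha\in\Gamma_+\setminus\{0\}$
\item $\hgt\beta=\sum_a[\beta]_a$ : height of $\beta\in\Gamma_+$
\item $\n_+\subset\g$ : Lie algebra with generators $e_a$ and relations $(\operatorname{ad}e_a)^{1+c_{ab}}e_b=0$, $a\neq b$
\item $\mult\alpha=\dim(\n_+)_\alpha$ and $\Delta_+=\{\alpha>0:\mult\alpha\neq0\}$; for symmetrizable $C$ these are the usual notions, by the Gabber--Kac theorem
\item $x_a=e^{-\alpha_a}$ : the variables of our power series
\item $\Exp f=\exp\sum_{n\geq1}\frac1nf(t^n,(x_a^n)_{a\in I})$
\item $\ch X=\sum\dim X_{\beta,n}\,e^{-\beta}t^{-n}$ for a $\Gamma_+\times\Z$-graded space $X$; we call $n$ the \emph{energy}
\end{itemize}
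Rational functions of $t$ are expanded in $t^{-1}$ when they are compared with characters. We shall use the identity
\begin{equation}\label{eq:hermite}
\sum_{j=0}^{c-1}\min\bigl(l,\lfloor(n+j)/c\rfloor\bigr)=\min(cl,n),\qquad c\geq1,\quad l,n\geq0.
\end{equation}
It holds because the integers $\lfloor(n+j)/c\rfloor$ add up to $n$ and differ by at most one.

\subsection{The canonical solution}
The first assertion below is a form of a result of \cite{KNT}. We include the proof because we also need the second.

\begin{prop}\label{prop:canonical}
The system \eqref{eq:Q} has a unique solution in $\C[[x_a]]_{a\in I}$ with constant terms $1$ such that each coefficient of $Q^{(a)}_m$ is bounded in $m$. The coefficients of $P_\mu/P$ are Laurent polynomials in $t$, and
\[
(P_\mu/P)|_{t=1}=\prod_{(a,m)\in\mu}Q^{(a)}_m .
\]
\end{prop}
\begin{proof}
Put $\kappa_{a,k}(b,l)=E_{ab}(k,l)-2\delta_{ab}\min(k,l)$. By iteration, the equations
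\begin{equation}\label{eq:y}
1-y_{a,k}^{-1}=x_a^k\prod_{b,l}y_{b,l}^{\kappa_{a,k}(b,l)}
\end{equation}
have a unique solution with $y_{a,k}\in1+x_a^k\C[[x]]$. By \eqref{eq:hermite}, the series $Q^{(a)}_m=\prod_ky_{a,k}^{\min(k,m)}$ solve \eqref{eq:Q}. They converge as $m\to\infty$.

Conversely, take a solution with bounded coefficients and put $y_{a,k}=(Q^{(a)}_k)^2/(Q^{(a)}_{k-1}Q^{(a)}_{k+1})$. Then $y_{a,k}\equiv1\bmod x_a^k$. So each coefficient of $\log Q^{(a)}_m$ is eventually an affine function of $m$, and being bounded, it is eventually constant. Summing second differences gives $Q^{(a)}_m=\prod_ky_{a,k}^{\min(k,m)}$. Now \eqref{eq:Q} becomes \eqref{eq:y}, which proves uniqueness.

For an integer-valued function $w$ on strings, let $P[w]$ be the sum \eqref{eq:P} with $\langle\la,\mu\rangle$ replaced by $\sum_{s\in\la}w(s)$. Let $\varepsilon_{a,k}$ be the indicator function of $(a,k)$. Passing to $P[w]-P[w-\varepsilon_{a,k}]$ multiplies each term by $1-t^{-m_{a,k}}$. Removing one string $(a,k)$ from $\la$, we find that $R[w]=P[w]/P$ satisfies
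\[
R[w]-R[w-\varepsilon_{a,k}]=x_a^k\,t^{w(a,k)-k}R[w+\kappa_{a,k}],\qquad R[0]=1.
\]
The terms of $R[w]$ of degree at most $n$ depend only on the values $w(a,k)$ with $k\leq n$. By induction on $n$, the recursion determines them and shows that they are Laurent polynomials in $t$. At $t=1$ the products $\prod y_{a,k}^{w(a,k)}$ obey the same recursion, by \eqref{eq:y}. So $R[w]|_{t=1}=\prod y_{a,k}^{w(a,k)}$. Take $w(s)=\langle\{s\},\mu\rangle$.
\end{proof}

\subsection{Kirillov--Reshetikhin modules}
Let $C$ be tamely laced and $q\in\C^\times$ not a root of unity. The KR module $W^{(a)}_m$ is the simple highest $\ell$-weight module over the quantum affinization of $\g$ whose $a$th Drinfeld polynomial is a $q^{d_a}$-string of length $m$, the other Drinfeld polynomials being $1$. Its normalized character is $e^{-m\omega_a}\chi(W^{(a)}_m)$.

\begin{thm}[{\cite[Section 6]{Her07}; see also \cite{KNS}}]\label{thm:her}
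If $C$ is tamely laced, the $q$-characters of the KR modules satisfy the $T$-system. In particular, their normalized characters satisfy \eqref{eq:Q}.
\end{thm}

\begin{lemma}\label{lem:bounded}
For each $\beta\in\Gamma_+$, the multiplicity of $m\omega_a-\beta$ in $W^{(a)}_m$ is bounded in $m$.
\end{lemma}
\begin{proof}
Let $v$ be a highest vector and $x^-_b(z)$ the lowering Drinfeld currents. Each component of the highest $\ell$-weight has at most one pole, counted with multiplicity. Hence $x_b^-(z)v$ is killed by a monic linear polynomial $p_b(z)$. The weight space is spanned by the coefficients of the series $X=x^-_{b_1}(z_1)\cdots x^-_{b_n}(z_n)v$ with $\sum\alpha_{b_i}=\beta$. Drinfeld's quadratic relation lets us move $x^-_{b_i}(z_i)$ to the right, at the cost of a factor $z_i-q^{r_{ij}}z_j$ for each $j>i$, with suitable integers $r_{ij}$. Thus $X$ is killed by the $n$ polynomials $p_{b_i}(z_i)\prod_{j>i}(z_i-q^{r_{ij}}z_j)$. They generate an ideal of codimension at most $n!$, so the coefficients of $X$ span a space of dimension at most $n!$.
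\end{proof}

\subsection{Weyl group symmetry}
Let $P^{(a)}$ be the part of $P$ that involves only $x_a$. By a classical identity, $P^{(a)}=\Exp(x_a/(t-1))$; this is also the rank one case of Proposition \ref{prop:char}. Thus $A_{\alpha_a}=1$ and $A_{k\alpha_a}=0$ for $k\geq2$.

\begin{prop}\label{prop:weyl}
As a series in the $x_b$ with $b\neq a$, the quotient $P_\mu/P^{(a)}$ has coefficients that are polynomials in $x_a$. The series $P/P^{(a)}$ is invariant under $s_a$. Consequently, if $\alpha\neq\alpha_a$ and $A_\alpha\neq0$, then $s_a\alpha>0$ and $A_{s_a\alpha}=A_\alpha$.
\end{prop}
\begin{proof}
Fix the strings of $\la$ of colour different from $a$, and let $\sum_{b\neq a}\beta_b\alpha_b$ be their contribution to $|\la|$. By \eqref{eq:hermite}, the sum over the strings of colour $a$ has the form
\[
G=\sum_\pi\frac{t^{\langle\pi,\nu\rangle-\langle\pi,\pi\rangle}}{\varphi_\pi}\,x_a^{|\pi|},
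\]
where $\pi$ runs over ordinary partitions, and $\nu$ is a partition of $\Lambda(h_a)+\sum_bc_{ab}\beta_b$. Here $\Lambda$ is as in Theorem \ref{thm:main}.

Let $t$ be a prime power and $M_\pi$ the finite $\mathbb F_t[[u]]$-module of type $\pi$. Then $|\Aut M_\pi|=t^{\langle\pi,\pi\rangle}\varphi_\pi$ and $|\Hom(M_\pi,M_\nu)|=t^{\langle\pi,\nu\rangle}$; see \cite[Chapter II]{Mac}. Sort the homomorphisms to $M_\nu$ by their image $N$. The groupoid of surjections onto $N$ with kernel isomorphic to $K$ has cardinality
\[
\frac{|\operatorname{Ext}^1(N,K)|}{|\Hom(N,K)|\,|\Aut K|}=\frac1{|\Aut K|}.
\]
Hence $G/P^{(a)}=\sum_{N\subseteq M_\nu}x_a^{\dim N}$. Since $M_\nu$ is self-dual, this is a palindromic polynomial of degree $|\nu|$. The same is then true for an indeterminate $t$, which proves the first two assertions. The last one follows by applying $\Exp^{-1}$, which commutes with $s_a$.
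\end{proof}

\section{Spaces of rational functions}\label{sec:functions}
\subsection{The character formula}
For $\beta\in\Gamma_+$ take variables $z_{a,i}$ with $1\leq i\leq[\beta]_a$, and say that $z_{a,i}$ has colour $a$. To \emph{merge} some variables of one colour means to set them all equal to a new variable. Fix a multipartition $\mu$ and put $w_a(k)=\sum_{(a,m)\in\mu}\min(k,m)$.

\begin{definition}\label{def:F}
Let $F^\mu_\beta$ be the space of rational functions $f$ of the $z_{a,i}$ with the following properties.
\begin{enumerate}[label=(F\arabic*),start=0]
\item The function $f$ is symmetric in the variables of each colour. Its denominator is a product of factors $z_{a,i}$ and $z_{a,i}-z_{b,j}$ with $a\neq b$.
\item If $k$ variables of colour $a$ are merged to $x$, and $l$ variables of colour $b\neq a$ are merged to $y$, the pole along $x=y$ has order at most $E_{ab}(k,l)$.
\item If $k$ variables of colour $a$ are merged to $x$, the pole along $x=0$ has order at most $w_a(k)$.
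\end{enumerate}
A homogeneous $f\in F^\mu_\beta$ has energy $\deg f+\hgt\beta$. We put $F^\mu=\bigoplus_\beta F^\mu_\beta$, $F=F^\emptyset$ and $F_+=\bigoplus_{\beta>0}F_\beta$.
\end{definition}

For fixed $\beta$, the energies are bounded below and the graded pieces are finite-dimensional.

\begin{prop}\label{prop:char}
We have $\ch F^\mu=P_\mu$.
\end{prop}
\begin{proof}
Fix $\beta$. For $|\la|=\beta$, let $\spe_\la$ be the operation that merges $k$ variables of colour $a$ to a variable $y_s$, for each string $s=(a,k)$ of $\la$. Fix a total order on $I$. Order partitions lexicographically, and order multipartitions by comparing the first colour in which they differ. Put
\[
F(\la)=\{f\in F^\mu_\beta:\spe_{\la'}f=0\text{ for all }\la'>\la\}.
\]
The map $\spe_\la$ is injective for the smallest $\la$. Hence the $F(\la)$ filter $F^\mu_\beta$, with successive quotients $\spe_\la F(\la)$.

Let $R_\la$ be the ring of polynomials in the $y_s$ that are symmetric in variables attached to equal strings. Set
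\[
\Phi_\la=\prod_{\{s,s'\},\ a=b}(y_s-y_{s'})^{2\min(k,l)}\prod_{(s,s'),\ a<b}(y_s-y_{s'})^{-E_{ab}(k,l)}\prod_sy_s^{-w_a(k)},
\]
where $s=(a,k)$ and $s'=(b,l)$ denote distinct members of $\la$. Then $\deg\Phi_\la+\hgt\beta=H(\la)-\langle\la,\mu\rangle$, and $R_\la$ has Hilbert series $1/\varphi_\la$ in $t^{-1}$. So it suffices to prove
\begin{equation}\label{eq:gr}
\spe_\la F(\la)=\Phi_\la R_\la.
\end{equation}

\emph{The inclusion $\subseteq$.} Let $f\in F(\la)$. Conditions (F1) and (F2) bound the poles of $\spe_\la f$ as required. To find its zeros, take members $s=(a,k)$ and $s'=(a,l)$ of $\la$ with $k\geq l$. Merge all strings except $s'$, obtaining a function $g$ with remaining variables $z_1,\dots,z_l$. Setting $z_1=y_s$ in $g$ gives $\spe_{\la'}f$ for some $\la'>\la$, which is zero. By the symmetry of $f$, the value of $(k+1)\partial_{z_1}g$ at $z_1=y_s$ is $\partial_{y_s}\spe_{\la'}f$, which is also zero. Thus $g$ is divisible by $\prod_j(z_j-y_s)^2$, and $\spe_\la f$ is divisible by $(y_s-y_{s'})^{2l}$.

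\emph{The inclusion $\supseteq$.} Divide the variables of colour $a$ into \emph{layers} $Z_{a,1},Z_{a,2},\dots$, where $|Z_{a,i}|$ is the number of strings of $\la$ of colour $a$ and length at least $i$. Let $n_{ab}(i,j)$ be the length of the intersection of intervals
\[
[(i-1)c_{ba},\,ic_{ba}]\cap[(j-1)c_{ab},\,jc_{ab}].
\]
If $S$ and $S'$ are sets of $k$ and $l$ positive integers, then
\begin{equation}\label{eq:overlap}
\sum_{i\in S,\,j\in S'}n_{ab}(i,j)\leq E_{ab}(k,l),\qquad
\sum_{i\in S}\bigl(w_a(i)-w_a(i-1)\bigr)\leq w_a(k).
\end{equation}
Indeed, the first sum is the measure of the intersection of a set of measure $c_{ba}k$ with a set of measure $c_{ab}l$. The second inequality follows from the concavity of $w_a$. Both are equalities for $S=\{1,\dots,k\}$ and $S'=\{1,\dots,l\}$.

Choose a symmetric polynomial $p_{a,i}$ in each layer, and define
\[
\Psi=\frac{\prod_{a,i}\Bigl(p_{a,i}(Z_{a,i})\prod_{z\neq z'\in Z_{a,i}}(z-z')\prod_{z\in Z_{a,i}}z^{w_a(i-1)-w_a(i)}\Bigr)}
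{\prod_{a<b}\prod_{i,j}\prod_{z\in Z_{a,i},\,z'\in Z_{b,j}}(z-z')^{n_{ab}(i,j)}}.
\]
Let $f$ be the sum of the images of $\Psi$ under all colour-preserving permutations of the variables. A term of this sum survives a merging only if the merged variables lie in distinct layers. Hence \eqref{eq:overlap} shows that each term satisfies (F1) and (F2), and so $f\in F^\mu_\beta$.

A term survives $\spe_{\la'}$ only if each string of $\la'$ meets each layer at most once. For each colour, this produces a $0$--$1$ matrix with row sums given by $\la'$ and column sums given by the transpose of $\la$. Such a matrix exists only if $\la'$ is dominated by $\la$ in that colour. Therefore $f\in F(\la)$.

For $\la'=\la$ the matrix is unique: a string of length $k$ occupies the layers $1,\dots,k$. By the equality case of \eqref{eq:overlap}, $\spe_\la f$ is a nonzero constant times $\Phi_\la\prod_{a,i}p_{a,i}(Y_{a,i})$. Here $Y_{a,i}$ consists of the $y_s$ of colour $a$ and length at least $i$. The products $\prod p_{a,i}(Y_{a,i})$ span a ring that contains the power sums of each $Y_{a,i}\setminus Y_{a,i+1}$. So they span $R_\la$, and \eqref{eq:gr} follows.
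\end{proof}

\subsection{A freeness property}
For $f\in F_\beta$ and $g\in F^\mu_\gamma$ define
\[
f*g=\sum_Sf(S)\,g(S^c),
\]
where $S$ runs over the sets of variables for $\beta+\gamma$ that contain $[\beta]_a$ variables of each colour $a$. We have
\[
E_{ab}(k,l)+E_{ab}(k',l')\leq E_{ab}(k+k',l+l'),
\]
and $w_a$ is nondecreasing. Hence $f*g\in F^\mu_{\beta+\gamma}$. So $F$ is a graded commutative algebra and $F^\mu$ is a graded $F$-module. Put
\[
K^\mu=F^\mu/(F_+*F^\mu).
\]

For $f\in F^\mu_{\beta+\alpha_a}$, expand $f$ at infinity in one variable $z$ of colour $a$:
\[
f=\sum_{n\in\Z}(\rho_{a,n}f)\,z^{-n-1}.
\]
This expansion commutes with merging the other variables, and it does not increase poles among them. Thus $\rho_{a,n}f\in F^\mu_\beta$. We let $\rho_{a,n}$ vanish on functions with no variable of colour $a$. Clearly
\begin{equation}\label{eq:der}
\rho_{a,n}(f*g)=(\rho_{a,n}f)*g+f*(\rho_{a,n}g).
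\end{equation}

Let $V$ and $M$ be the graded duals of $F$ and $F^\mu$, graded so that $\ch V=P$ and $\ch M=P_\mu$. Let $\vac\in V$ and $v\in M$ be dual to the constant function $1$. Let $e_{a,n}$ be the transpose of $\rho_{a,n}$; it has degree $(\alpha_a,-n)$. With $e_a(z)=\sum_ne_{a,n}z^{-n-1}$, we have
\begin{equation}\label{eq:corr}
\langle f,\,e_{a_1}(z_1)\cdots e_{a_r}(z_r)v\rangle=f(z_1,\dots,z_r),
\end{equation}
expanded in the region $|z_1|\gg\dots\gg|z_r|$. The same holds for $\vac$. In particular, the $e_{a,n}$ generate $V$ from $\vac$ and $M$ from $v$.

Let $\LL$ be the Lie algebra of operators on $V\oplus M$ generated by the $e_{a,n}$, and put $\cc=\LL\vac\subset V$. The space $\cc$ does not depend on $\mu$.

\begin{prop}\label{prop:free}
We have $P=\Exp(\ch\cc)$ and $\ch K^\mu=P_\mu/P$.
\end{prop}
\begin{proof}
The transposes of $*$ are a coproduct $\Delta\colon V\to V\otimes V$ and a coaction $\Delta\colon M\to V\otimes M$. By \eqref{eq:der},
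\begin{equation}\label{eq:prim}
\Delta\circ\xi=(\xi\otimes1+1\otimes\xi)\circ\Delta,\qquad\xi\in\LL.
\end{equation}
Let $\pp\subset\LL$ be the annihilator of $\vac$. The surjection $U(\LL)/U(\LL)\pp\to V$ is a morphism of coalgebras. By the Poincar\'e--Birkhoff--Witt theorem its source is the coalgebra $\Sym(\LL/\pp)$, whose primitive elements form $\LL/\pp\cong\cc$. A nonzero homogeneous element of least height in the kernel would be primitive. The map is injective on primitive elements, so the kernel is zero. This proves $P=\Exp(\ch\cc)$.

Choose homogeneous $\xi_1,\xi_2,\ldots\in\LL$ that give a basis of $\LL/\pp$. We have just seen that the ordered monomials $\xi^{\mathbf n}\vac$ form a basis of $V$. Put $M_0=U(\pp)v$. Every $m\in M$ can be written as $\sum_{\mathbf n}\xi^{\mathbf n}m_{\mathbf n}$ with $m_{\mathbf n}\in M_0$. By \eqref{eq:prim}, we have $\Delta m_{\mathbf n}=\vac\otimes m_{\mathbf n}$ and
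\[
\Delta m=\sum_{\mathbf k\leq\mathbf n}\binom{\mathbf n}{\mathbf k}\,\xi^{\mathbf k}\vac\otimes\xi^{\mathbf n-\mathbf k}m_{\mathbf n}.
\]
If $\mathbf n$ is maximal with $m_{\mathbf n}\neq0$, the coefficient of $\xi^{\mathbf n}\vac$ in $\Delta m$ is $m_{\mathbf n}$. It follows that the $m_{\mathbf n}$ are unique, so $\ch M=\ch V\ch M_0$. It also follows that $M_0=\{m:\Delta m=\vac\otimes m\}$. This is the annihilator of $F_+*F^\mu$, that is, the graded dual of $K^\mu$.
\end{proof}

\section{Proof of the main theorems: Kac polynomials}\label{sec:kac}
We use standard facts on vertex algebras and Lie conformal algebras, all of which are in \cite{Kac98}.

\subsection{Positivity}
The operator $\partial=\sum\partial/\partial z_{a,i}$ preserves $F$. Indeed, it commutes with merging and kills differences of variables. Let $T\colon V\to V$ be its transpose, which raises the energy by one. Put $e_a=e_{a,-1}\vac$.

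\begin{lemma}\label{lem:va}
The space $V$ is a vertex algebra with vacuum $\vac$ and translation operator $T$, generated by the fields $e_a(z)$. The space $\cc$ is spanned by the vectors
\begin{equation}\label{eq:span}
T^k\,e_{a_1,n_1}\cdots e_{a_r,n_r}\,e_b,\qquad k,r\geq0,\quad n_i\geq0.
\end{equation}
It is a Lie conformal algebra, and $T$ is injective on it.
\end{lemma}
\begin{proof}
Energies in $V_\beta$ are bounded below, so each $e_a(z)$ is a field. We have $T\vac=0$ and $[T,e_a(z)]=\partial_ze_a(z)$. The series $e_a(z)\vac$ has no negative powers of $z$, because $F_{\alpha_a}=\C[z]$. By \eqref{eq:corr}, (F0) and (F1),
\begin{equation}\label{eq:local}
(z-w)^{\min(c_{ab},c_{ba})}[e_a(z),e_b(w)]=0\qquad(a,b\in I).
\end{equation}
The existence theorem \cite[Theorem 4.5]{Kac98} now gives the vertex algebra structure.

The vectors \eqref{eq:span} span the Lie conformal subalgebra generated by the $e_a$. By the commutator formula, their modes span the image of $\LL$ in $\operatorname{End}V$. Applying these modes to $\vac$ gives back the span of \eqref{eq:span}, which is therefore $\cc$.

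Finally, let $\beta>0$. Multiplication by $p=\sum z_{a,i}$ preserves $F_\beta$, and $[\partial,p]=\hgt\beta\neq0$. The operator $\partial$ is locally nilpotent on $F_\beta$, since it lowers the energy. Hence $F_\beta=\C[p]\otimes\ker\partial$ and $\partial$ is surjective. So $T$ is injective on $V_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kac} (i)]
Since $T$ is injective, $\ch\cc=\ch(\cc/T\cc)/(1-t^{-1})$. Comparing Proposition \ref{prop:free} with \eqref{eq:P}, we get
\begin{equation}\label{eq:A}
A_\alpha(t)=\sum_k\dim(\cc/T\cc)_{\alpha,\,1-k}\;t^k .
\end{equation}
The space $\cc/T\cc$ is spanned by the vectors \eqref{eq:span} that contain no factor $T$. Their energies are $1-\sum n_i\leq1$, so no negative power of $t$ occurs in \eqref{eq:A}. The sum is finite because the energies in $V_\alpha$ are bounded below.
\end{proof}

\subsection{The constant term}
Consider the relations
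\begin{equation}\label{eq:drinfeld}
\begin{gathered}
{}[e_a(z),e_a(w)]=0,\qquad(z-w)[e_a(z),e_b(w)]=0,\\
[e_a(z_0),[e_a(z_1),\dots,[e_a(z_{c_{ab}}),e_b(w)]\dots]]=0\qquad(a\neq b).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:quot}
Let $U$ be a $\Gamma_+\times\Z$-graded vertex algebra generated by vectors $e_a$ of degree $(\alpha_a,1)$ whose fields satisfy \eqref{eq:drinfeld}. Then there is a surjective homomorphism $V\to U$ with $e_a\mapsto e_a$.
\end{lemma}
\begin{proof}
Let $\phi$ be a homogeneous linear form on $U$. By the first two relations, the series $\langle\phi,e_{a_1}(z_1)\cdots e_{a_r}(z_r)\vac\rangle$ are the expansions of a single function
\[
f=g\Big/\prod_{a<b}\prod_{i,j}(z_{a,i}-z_{b,j}),
\]
where $g$ is a polynomial that is symmetric in each colour. The difference of the two expansions of $1/(z-w)$ is the delta function. Hence the third relation says that $g$ vanishes when $c_{ab}+1$ variables of colour $a$ are equal to one variable of colour $b$.

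We check (F1). Write $c=c_{ab}$, and take variables $z_1,\dots,z_k$ of colour $a$ and $y_1,\dots,y_l$ of colour $b$. Suppose $k>c$, and regard $g$ as a symmetric polynomial in $z_1-y_j,\dots,z_k-y_j$. It vanishes when $c+1$ of these differences vanish. So it lies in the ideal generated by their elementary symmetric polynomials of degrees $k-c,\dots,k$. After the $z_i$ are merged to $x$, it is thus divisible by $\prod_j(x-y_j)^{k-c}$. Merging the $y_j$ to $y$ leaves a pole of $f$ of order at most $kl-(k-c)l=cl$. For $k\leq c$ this bound is trivial. Exchanging $a$ and $b$ gives the bound $c_{ba}k$.

Therefore $f\in F$. The map $\phi\mapsto f$ embeds the graded dual of $U$ into $F$. By \eqref{eq:corr}, its transpose sends $\vac$ to $\vac$ and commutes with all $e_{a,n}$. So it is a surjective homomorphism of vertex algebras.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kac} (ii) and (iii)]
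The zeroth product makes $\cc/T\cc$ a Lie algebra. Its part $\mathfrak m$ of energy $1$ is a subalgebra, and $A_\alpha(0)=\dim\mathfrak m_\alpha$ by \eqref{eq:A}. A vector \eqref{eq:span} with $k=0$ has energy $1$ only if all $n_i$ vanish. So the $e_a$ generate $\mathfrak m$. For $a\neq b$, the reflection $s_a$ sends $(1+c_{ab})\alpha_a+\alpha_b$ to $\alpha_b-\alpha_a$, which is not positive. By Proposition \ref{prop:weyl} and \eqref{eq:A},
\begin{equation}\label{eq:serre}
\cc_{(1+c_{ab})\alpha_a+\alpha_b}=0.
\end{equation}
Hence the Serre relations hold in $\mathfrak m$, and $\n_+$ surjects onto $\mathfrak m$.

Conversely, let $U$ be the vacuum module of the loop algebra $\n_+\otimes\C[u^{\pm1}]$. Its generating fields satisfy \eqref{eq:drinfeld}. The homomorphism of Lemma \ref{lem:quot} maps $\cc$ onto $\C[T]\otimes\n_+$, and hence maps $\mathfrak m$ onto $\n_+$. Thus $\mathfrak m\cong\n_+$, which proves (ii).

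By (ii), $A_\alpha\neq0$ for $\alpha\in\Delta_+$, and the invariance under $s_a$ follows from Proposition \ref{prop:weyl}. It remains to show that $A_\alpha\neq0$ implies $\alpha\in\Delta_+$. We use induction on the height, and may assume that $\alpha$ is not a simple root. If $\alpha(h_a)>0$ for some $a$, we apply the induction hypothesis to $s_a\alpha$. Otherwise $\alpha(h_a)\leq0$ for all $a$. The support of $\alpha$ is connected, because the series $P$ of a disconnected diagram is the product of the series of its components. So $\alpha$ is an imaginary root by \cite[Lemma 5.3]{Kac90}.
\end{proof}

\begin{example}
Let $I=\{1,2\}$, $c_{12}=1$ and $c_{21}=5$. The submodule count in the proof of Proposition \ref{prop:weyl} gives
\[
\frac{A_{2\alpha_1+5\alpha_2}(t)}{t-1}=\frac1{t(t-1)}+\frac{1+t+\dots+t^5}{(t^2-1)(t^2-t)}-\frac3{(t-1)^2}.
\]
Hence $A_{2\alpha_1+5\alpha_2}=t^2+t+2$. This root has multiplicity $2$, and it enters \eqref{eq:main} with $A_\alpha(1)=4$.
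\end{example}

\subsection{Drinfeld's relations at $q=1$}
Let $\widehat\n$ be the Lie algebra with generators $e_{a,n}$ $(a\in I,\ n\in\Z)$ and relations \eqref{eq:drinfeld}. Give $e_{a,n}$ the degree $(\alpha_a,n)$. In untwisted affine type these are the relations of the positive half of the toroidal Lie algebra of \cite{MRY}.

\begin{thm}\label{thm:current}
Assume that $\min(c_{ab},c_{ba})\leq1$ for all $a,b$. Then $\dim\widehat\n_{\alpha,d}=A_\alpha(1)$ for all $\alpha>0$ and $d\in\Z$.
\end{thm}
\begin{proof}
Let $\cc'$ be the Lie conformal algebra generated by the series $e_a(z)$ with coefficients in $\widehat\n$. The relations \eqref{eq:drinfeld} are conformal, so $\widehat\n$ is the maximal formal distribution Lie algebra $\cc'[u^{\pm1}]/(T+\partial_u)$; see \cite[Section 2.7]{Kac98}. Lemma \ref{lem:quot}, applied to the enveloping vertex algebra of $\cc'$, gives a homomorphism $\cc\to\cc'$.

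On the other hand, the fields $e_a(z)$ on $V$ satisfy \eqref{eq:drinfeld}, by \eqref{eq:local} and \eqref{eq:serre}. This gives a homomorphism $\cc'\to\cc$. Both maps fix the generators, so $\cc'\cong\cc$. By Lemma \ref{lem:va} and \eqref{eq:A}, $\cc_\alpha$ is a free $\C[T]$-module of rank $A_\alpha(1)$. Each element of a homogeneous basis contributes one mode in each degree $d$.
\end{proof}

\section{Proof of the main theorems: characters}\label{sec:main}
\subsection{The action of $\g$}
We keep $\mu$ and $\Lambda$ as in Theorem \ref{thm:main}. For $f\in F^\mu_\beta$, define a function of the variables for $\beta+\alpha_a$ by
\begin{equation}\label{eq:sigma}
\sigma_af=\sum_if(\widehat z_{a,i})\Bigl(\frac{\Lambda(h_a)}{z_{a,i}}-\sum_{(b,j)\neq(a,i)}\frac{C_{ab}}{z_{a,i}-z_{b,j}}\Bigr).
\end{equation}
The hat means that $z_{a,i}$ is omitted. Operators of this shape are familiar from the work of Schechtman and Varchenko \cite{SV}.

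\begin{lemma}\label{lem:sigma}
We have $\sigma_aF^\mu_\beta\subseteq F^\mu_{\beta+\alpha_a}$.
\end{lemma}
\begin{proof}
The two terms with a pole at $z_{a,i}=z_{a,j}$ combine into a divided difference, so (F0) holds. The bracket in \eqref{eq:sigma} does not affect the conditions (F1) and (F2) in which no variable of colour $a$ is merged.

Now merge $k$ variables of colour $a$ to $x$. Write $f_j$ for $f$ with $j$ variables of colour $a$ merged to $x$. The divided differences within the merged set add up to $k\,\partial_xf_{k-1}$. Merge also $l$ variables of colour $b\neq a$ to $y$. Up to terms whose pole along $x=y$ has order at most $E_{ab}(k,l)$, the function $\sigma_af$ becomes
\[
k\Bigl(\partial_x+\frac{c_{ab}l}{x-y}\Bigr)f_{k-1}.
\]
The pole of $f_{k-1}$ has order at most $p=E_{ab}(k-1,l)$. If $p<c_{ab}l$, then $p+1\leq E_{ab}(k,l)$, which suffices. If $p=c_{ab}l$, the operator in brackets is $(x-y)^{-p}\partial_x(x-y)^p$, and it preserves the bound $p$. This proves (F1).

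Along $x=0$ the relevant expression is $k(\partial_x+\Lambda(h_a)/x)f_{k-1}$. Either $w_a(k-1)+1\leq w_a(k)$ or $w_a(k-1)=\Lambda(h_a)$. So the same argument proves (F2).
\end{proof}

\begin{prop}\label{prop:action}
The space $K^\mu$ is an integrable $\g$-module in category $\mathcal O$, in which $K^\mu_\beta$ has weight $\Lambda-\beta$. The raising and lowering Chevalley generators act by $\rho_{a,0}$ and $\sigma_a$, and they preserve the energy.
\end{prop}
\begin{proof}
Both operators preserve the energy. Splitting the inner sum in \eqref{eq:sigma}, we see that
\[
\sigma_a(f*g)=(\sigma_af)*g+f*(\sigma_ag)\qquad(f\in F,\ g\in F^\mu),
\]
where $\sigma_a$ acts on $F$ with $\Lambda=0$. We also have $\rho_{a,0}F_+\subseteq F_+$, because $\rho_{a,0}$ kills $F_{\alpha_a}=\C[z]$. Together with \eqref{eq:der}, this shows that $\sigma_a$ and $\rho_{a,0}$ descend to $K^\mu$.

Let $f\in F^\mu_\beta$. Expand \eqref{eq:sigma} at infinity in a variable $u$ of colour $b$, and take the coefficient of $u^{-1}$. The term with $z_{a,i}=u$ occurs only for $a=b$, and it contributes $(\Lambda-\beta)(h_a)f$. In the other terms, separate the summand $C_{ab}/(u-z_{a,i})$ from the rest of the bracket. This gives
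\[
\rho_{b,0}\sigma_af=\delta_{ab}(\Lambda-\beta)(h_a)f+\sigma_a\rho_{b,0}f+C_{ab}\sum_{n\geq0}z^n*\rho_{b,-n-1}f,
\]
where $z^n\in F_{\alpha_a}$. The last sum is finite and lies in $F_+*F^\mu$. Hence $[\rho_{b,0},\sigma_a]=\delta_{ab}h_a$ on $K^\mu$.

By Propositions \ref{prop:canonical} and \ref{prop:free}, each $K^\mu_\beta$ is finite-dimensional. By Proposition \ref{prop:weyl}, only finitely many of them are nonzero once the $[\beta]_b$ with $b\neq a$ are fixed. Thus $K^\mu$ is a direct sum of finite-dimensional modules over the $\mathfrak{sl}_2$ attached to $a$. For $b\neq a$, the operator $(\operatorname{ad}\sigma_a)^{1+c_{ab}}\sigma_b$ commutes with $\rho_{a,0}$ and has negative weight under $h_a$. On each such summand it is a highest vector of negative weight in a finite-dimensional space of linear maps, so it vanishes. The Serre relations for the $\rho_{a,0}$ follow in the same way.
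\end{proof}

\subsection{The product formula}
\begin{proof}[Proof of Theorem \ref{thm:main}]
For (i), take the module $K^\mu$ of Proposition \ref{prop:action}. Its graded character is given by Proposition \ref{prop:free}, and its character by Proposition \ref{prop:canonical}.

For (ii), let $\mu=\{(a,m)\}$. If the coefficient of $\alpha_a$ in $|\la|$ is at most $m$, then $\langle\la,\mu\rangle$ equals this coefficient. So, modulo $x_a^{m+1}$, the series $P_\mu$ is obtained from $P$ by the substitution $x_a\mapsto tx_a$. Write $A_\alpha=\sum_kA_{\alpha,k}t^k$. By \eqref{eq:P} and Theorem \ref{thm:kac},
\begin{equation}\label{eq:graded}
\frac{P_\mu}P\equiv\prod_{\alpha\in\Delta_+}\ \prod_{k\geq0}\ \prod_{j=0}^{[\alpha]_a-1}(1-t^{k+j}e^{-\alpha})^{-A_{\alpha,k}}\pmod{x_a^{m+1}}.
\end{equation}
Setting $t=1$ and letting $m\to\infty$ gives \eqref{eq:main}.

For (iii), Theorem \ref{thm:her} and Lemma \ref{lem:bounded} show that the normalized KR characters form a solution of \eqref{eq:Q} with bounded coefficients. By Proposition \ref{prop:canonical}, it is the canonical solution.
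\end{proof}

\begin{remark}
Formula \eqref{eq:graded} refines \eqref{eq:main}. It shows that the whole polynomial $A_\alpha(t)$, and not only its value at $1$, is determined by the graded characters of the modules $K^\mu$.
\end{remark}

\subsection{Finite and affine types}
\begin{proof}[Proof of Corollary \ref{cor:aff}]
Choose coprime positive integers $d_a$ with $d_aC_{ab}=d_bC_{ba}$. For a multipartition $\la$ and a real number $s\geq0$, let $N_a(s)$ be the number of strings $(a,k)\in\la$ with $d_ak>s$. Since $E_{ab}(k,l)=(c_{ab}/d_b)\min(d_ak,d_bl)$, we have
\[
H(\la)=\frac12\int_0^\infty\sum_{a,b}\frac{C_{ab}}{d_b}N_a(s)N_b(s)\,ds.
\]
The symmetric matrix $(C_{ab}/d_b)$ is positive definite in finite type and positive semidefinite in affine type. So in both cases $P$ contains no positive power of $t$. By Theorem \ref{thm:kac} (i), this forces $\deg A_\alpha\leq1$. Taking the coefficient of $t^0$ in \eqref{eq:P} then gives
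\begin{equation}\label{eq:zero}
\sum_{H(\la)=0}e^{-|\la|}=\prod_{\alpha>0}(1-e^{-\alpha})^{-A_{\alpha,1}}.
\end{equation}
In finite type the left side is $1$, so $A_\alpha=A_\alpha(0)=\mult\alpha$.

In affine type, the kernel of $(C_{ab}/d_b)$ is spanned by the vector $(n_a)$ of dual Kac labels, which are coprime. Hence $H(\la)=0$ if and only if $N_a(s)=\nu(s)n_a$ for all $a$, where $\nu$ is a nonincreasing step function with nonnegative integer values. The function $N_a$ jumps only at multiples of $d_a$. So $\nu$ jumps only at multiples of $L=\operatorname{lcm}(d_a)$. Such functions $\nu$ correspond to ordinary partitions $\pi$, and
\[
|\la|=|\pi|\,\delta',\qquad\delta'=\sum_a(L/d_a)\,n_a\alpha_a.
\]
The vector $\delta'$ is proportional to $\delta$, and we compare their coefficients at the node $0$ of \cite[Chapter 4]{Kac90}, where $n_0=1$. The pair $(L/d_0,[\delta]_0)$ is $(1,1)$ in untwisted types, $(4,2)$ in type $A_{2l}^{(2)}$, and $(r,1)$ in the other twisted types. Thus $\delta'=r\delta$ in all cases.

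The left side of \eqref{eq:zero} is therefore $\prod_{k\geq1}(1-e^{-kr\delta})^{-1}$, which determines $A_{\alpha,1}$. The constant terms are given by Theorem \ref{thm:kac} (ii), and the formula for the limit follows from \eqref{eq:main}.
\end{proof}

\end{document}
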